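# Profinite homogeneity of right-angled Coxeter groups and graph products of finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph product of finite groups, and in particular every right-angled Coxeter group, is profinitely homogeneous: two tuples that differ by an automorphism of the profinite completion differ by an automorphism of the group. It follows that automorphism orbits in these groups are separable, and are determined by the measures they induce on finite groups. No hyperbolicity or rigidity assumption is made. The statement fails for right-angled Artin groups.

## 1. Introduction

Let $G$ be a finitely generated residually finite group. Two tuples in the same $\mathrm{Aut}(G)$-orbit are also in the same $\mathrm{Aut}(\widehat G)$-orbit. Following André and Paolini [AP25], we call $G$ *profinitely homogeneous* if the converse holds for tuples of every length. They proved that, for finitely generated virtually abelian groups, this property is equivalent to homogeneity in the sense of model theory, and they constructed crystallographic groups that do not have it. For Coxeter groups that are not virtually abelian, their results concern first-order types only.

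Beyond virtually abelian groups, the literature mostly treats one orbit at a time. In free groups, where the question goes back to Lubotzky, it was answered for primitive elements by Puder and Parzanchevski [PP15], and for commutators, surface words and related words in [HMP20, Wil21, AF25]. Wang and Xu [WX26] treat simple closed curves on surfaces, and free factors are detected in [GJ23, JSZ26]. Xu [Xu26] controls all automorphisms at once for lattices $\Gamma$ in $\mathrm{PSL}_2(\mathbb C)$, by proving that $\mathrm{Out}(\widehat\Gamma)\simeq\mathrm{Out}(\Gamma)$.

Right-angled Coxeter groups are determined among Coxeter groups by their finite quotients [CHMV23], but their completions may have uncountably many outer automorphisms. Our main result shows that these new automorphisms never merge two orbits. Recall that a *graph product of finite groups* is the quotient of a free product of finitely many finite groups in which prescribed pairs of factors commute. It is a *right-angled Coxeter group* when all factors have order 2.

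**Theorem 1.1.** *Every graph product of finite groups is profinitely homogeneous. In particular, every right-angled Coxeter group is profinitely homogeneous.*

We know of no earlier proof even for $\mathbb Z/2*\mathbb Z/2*\mathbb Z/2$ or $\mathrm{PSL}_2(\mathbb Z)$. We will prove the following more precise statement.

**Theorem 1.2.** *Let $G$ be a graph product of finite groups, and let $u_1,\dots,u_m$ and $v_1,\dots,v_m$ be finite tuples in $G$. Suppose that some automorphism of $\widehat G$ maps each $u_j$ to a conjugate of $v_j$. Then some automorphism of $G$ maps each $u_j$ to a $G$-conjugate of $v_j$.*

**Corollary 1.3.** *Let $G$ be a graph product of finite groups. Every $\mathrm{Aut}(G)$-orbit in $G^n$ is closed in the profinite topology. Moreover, for $u,v\in G^n$, the following are equivalent:*

1. *$u$ and $v$ are in the same $\mathrm{Aut}(G)$-orbit;*
2. *for every finite group $Q$ and uniformly random $f\in\mathrm{Hom}(G,Q)$, the tuples $f(u)$ and $f(v)$ have the same distribution;*
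3. *for every finite group $Q$, the tuples $u$ and $v$ have the same set of images under epimorphisms $G\to Q$.*

The finiteness of the factors cannot be dropped.

**Example 1.4.** The right-angled Artin group $F(a,b)\times\langle z\rangle$ is not profinitely homogeneous. Choose $\lambda\in\widehat{\mathbb Z}^\times$ and $\nu\in\widehat{\mathbb Z}$ with $\lambda+5\nu=2$. The automorphism $a\mapsto az^\nu$, $b\mapsto b$, $z\mapsto z^\lambda$ of the completion sends $a^5z$ to $a^5z^2$. However, the image of $a^5z$ under an automorphism of the discrete group has $z$-exponent $\pm1$ modulo 5.

The proof of Theorem 1.2 has three stages.

In Section 3 we compare two free products of finite groups inside a common completion. An element lying in both defines a pattern of lines in the boundary, as in [CM11]. The cuts of this pattern are the relations of a finitely presented module over a free group algebra. A local-global principle for such modules shows that the completion detects the smallest cuts. We deduce that the two groups are conjugate, or have a common free factor, or are essentially orbifold groups with the same boundary.

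In Section 4 we pass to arbitrary free products, by solving equations in free products of finite quotients. In Section 5 we find, in any graph product, a splitting that is preserved by a suitable modification of the given automorphism, and we cut the tuples along it. For the induction we must work with cosets of parabolic subgroups as well as with elements.

We borrow several tools: a flatness theorem of Garrido and Jaikin-Zapirain [GJ23], the thin cuts of Dicks and Dunwoody [DD89] in the form given by Krön [Krö10], the analysis of crossing minimum cuts from [DKL76], and a device of Diekert and Lohrey [DL08] for equations in free products. The use of retractions follows Minasyan [Min12], and the induction on invariant special subgroups is in the spirit of Day and Wade [DW19].

**Question 1.5.** Are even Coxeter groups profinitely homogeneous? Which right-angled Artin groups are?

### 1.1. Notation

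A bar denotes closure in a profinite group or space. Morphisms between profinite objects are continuous. We write $\mathrm{ad}(g)$ for $h\mapsto ghg^{-1}$.

## 2. Preliminaries

### 2.1. Graph products

Let $G$ be the graph product of non-trivial finite groups $(G_s)_{s\in S}$ over a finite graph with vertex set $S$. For $D\subset S$, the *special subgroup* $G_D$ is generated by the $G_s$ with $s\in D$. Let $\rho_D$ be the retraction onto $G_D$ that kills the other factors. The closure of $G_D$ is $\widehat G_D$, and $\rho_D\rho_E=\rho_{D\cap E}$. Hence $\widehat G_D\cap\widehat G_E=\widehat G_{D\cap E}$.

Let $D^\perp$ be the set of vertices outside $D$ that are adjacent to all of $D$. Put $\mathrm{lk}(s)=\{s\}^\perp$ and $\mathrm{st}(s)=\mathrm{lk}(s)\cup\{s\}$. A subgroup $P=gG_Dg^{-1}$ is *parabolic of type $D$*, and we put $P^\perp=gG_{D^\perp}g^{-1}$. Any intersection of parabolic subgroups is parabolic, and a proper inclusion of parabolic subgroups gives a proper inclusion of types [AM15].

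A *visual tree* is the Bass–Serre tree of a decomposition of $G$ as a finite tree of special subgroups. We denote by $T_s$ the visual tree of $G_{S\setminus s}*_{G_{\mathrm{lk}(s)}}G_{\mathrm{st}(s)}$.

### 2.2. Profinite trees

Let $T$ be a visual tree, or the tree of a splitting of a finitely generated virtually free group $G$ over finite groups. The vertex and edge groups are separable and carry their full profinite topology. Replacing each orbit $G/G_c$ by $\widehat G/\overline{G_c}$ gives a profinite tree $\widehat T\supset T$, in which the closure of a subtree of $T$ is a profinite subtree. We use the following standard facts [Rib17].

**(T1)** The sequence $0\to\mathbb F_2[[E(\widehat T)]]\to\mathbb F_2[[V(\widehat T)]]\to\mathbb F_2\to0$ is exact. So two vertices $c,c'$ bound a unique chain $[c,c']$. It is supported in every profinite subtree containing $c$ and $c'$. Its support is finite exactly when a finite path joins $c$ to $c'$.

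**(T2)** A finite subgroup fixes a vertex in every profinite subtree that it preserves. A subgroup fixing two distinct vertices fixes an edge, and it fixes the finite path between them if there is one.

**(T3)** Let $h\in G$ be hyperbolic, with axis $\alpha$. Then $h$ fixes no vertex of $\widehat T$, and $\overline\alpha=\overline{\langle h\rangle}\alpha$ is the smallest $h$-invariant profinite subtree. If $c\in\alpha$, $\lambda\in\widehat{\mathbb Z}$, and a finite path joins $h^\lambda c$ to $T$, then $\lambda\in\mathbb Z$. In particular $\overline\alpha\cap T=\alpha$.

Fact (T3) goes back to [RSZ98]. One checks it by replacing the vertex and edge groups with their images in a finite quotient of $G$ in which no turn of $\alpha$ degenerates. Then $\alpha$ embeds in a tree on which a virtually free group acts properly, and there cyclic subgroups are separable and carry their full profinite topology.

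**Lemma 2.1.** *Let $G$ be a graph product of finite groups, $D,E\subset S$ and $g\in\widehat G$.*

1. *$\widehat G_D\cap g\widehat G_Eg^{-1}\leq\rho_D(g)\widehat G_{D\cap E}\,\rho_D(g)^{-1}$.*
2. *If $g\widehat G_Dg^{-1}\leq\widehat G_E$, then $D\subset E$ and $g\in\widehat G_E\widehat G_{D^\perp}$. In particular the normalizer of $\widehat G_D$ is $\widehat G_D\times\widehat G_{D^\perp}$. The same holds in $G$.*
3. *$\overline P\cap\overline Q=\overline{P\cap Q}$ for parabolic subgroups $P,Q\leq G$.*
4. *Every finite subgroup of $\widehat G$ is conjugate into $G_K$ for some clique $K$.*
5. *A finitely generated subgroup of $G$ that is conjugate in $\widehat G$ into $\widehat G_D$ is conjugate in $G$ into $G_D$.*

*Proof.* For (1), apply $\rho_D$.

(2) Projecting to $\prod_sG_s$ gives $D\subset E$. The element $\rho_E(g)^{-1}g$ centralizes $\widehat G_D$. Each $G_s$ fixes a unique vertex of $\widehat T_s$, so its normalizer is $\widehat G_{\mathrm{st}(s)}$. Hence $\rho_E(g)^{-1}g\in\bigcap_{s\in D}\widehat G_{\mathrm{st}(s)}\subset\widehat G_D\widehat G_{D^\perp}$.

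(3) We use induction on $|S|$. Take $P=G_D$ and $Q=gG_Eg^{-1}$ with $g\in G$. Changing $g$ within its double coset, assume $\rho_D(g)=\rho_E(g)=1$. Applying both retractions shows that an element of $\overline P\cap\overline Q$ lies in $\widehat G_{D\cap E}$ and commutes with $g$. So we may assume $D=E\neq S$.

Pick $s\notin D$, and let $v\in T_s$ be the vertex with stabilizer $G_{S\setminus s}$. The group $\overline P\cap\overline Q$ fixes the path from $v$ to $gv$. At a vertex in the other orbit, all incident edges have the same stabilizer. So the result follows by applying the induction hypothesis successively at the vertices of this path that lie in $Gv$.

(4) This follows from (T2) by induction, using $T_s$ with $\mathrm{st}(s)\neq S$.

(5) Let $s\notin D$. By (T3), the subgroup is elliptic in $T_s$. It has trivial image in $G_s$, so it lies in a parabolic subgroup of type $S\setminus s$. Intersect these parabolic subgroups. ∎

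An automorphism of $G$ or $\widehat G$ is *pure* if it maps each $G_s$ to a conjugate. Given a pure $\Phi\in\mathrm{Aut}(\widehat G)$, we call $D\subset S$ *invariant* if $\Phi(\widehat G_D)$ is conjugate to $\widehat G_D$. A closed subgroup of a profinite group is not conjugate to a proper subgroup of itself. So it is enough that both $\Phi$ and $\Phi^{-1}$ map $\widehat G_D$ into a conjugate of itself.

**Lemma 2.2.**

1. *For every $\Phi\in\mathrm{Aut}(\widehat G)$ there is $\alpha\in\mathrm{Aut}(G)$ such that $\alpha^{-1}\Phi$ is pure.*
2. *Let $\Phi$ be pure. If $\Phi(\widehat G_D)=g\widehat G_Dg^{-1}$, then $\Phi(\widehat G_{D^\perp})=g\widehat G_{D^\perp}g^{-1}$. In particular links are invariant. Intersections of invariant sets are invariant.*

*Proof.* (1) By Lemma 2.1(4), for each maximal clique $K$, $\Phi$ maps $G_K$ onto a conjugate of $G_{K'}$ for a maximal clique $K'$. Let $\pi:\widehat G\to\prod_sG_s$ be the projection. The isomorphisms $\pi\Phi:G_K\to G_{K'}$ agree on overlaps, so they define an endomorphism $\alpha$ of $G$. On each $G_K$, it equals $\Phi$ followed by a conjugation.

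Define $\beta$ from $\Phi^{-1}$ in the same way. Then $\beta\alpha$ and $\alpha\beta$ restrict to inner automorphisms of each $G_K$, so they preserve each $G_s$ and are automorphisms. Thus $\alpha$ is an automorphism, and $\alpha^{-1}\Phi$ is pure.

(2) The map $\Phi$ sends the normalizer of $\widehat G_D$ to $g(\widehat G_D\times\widehat G_{D^\perp})g^{-1}$. A conjugate of $G_s$ with $s\in D^\perp$ that lies in this product has trivial projection to the first factor. The last assertion follows from Lemma 2.1(1). ∎

### 2.3. Aligning two trees

**Lemma 2.3.** *Let $G$ and $G'$ be graph products of finite groups with the same profinite completion $\Pi$, acting on visual trees $T$ and $T'$ with the same completion. Let $U\leq G\cap G'$ be finitely generated. Then there are a vertex $c$ of $T$ and an element $z\in\Pi$ centralizing $U$ such that $zc\in T'$.*

*Proof.* Suppose that $U$ fixes a vertex $c$ of $T$. We may assume that the stabilizer of $c$ is $G_D$. By Lemma 2.1(5) applied to $G'$, the group $U$ fixes a vertex $gc$ of $T'$, for some $g\in\Pi$. For $u\in U$ we have $g^{-1}ug\in\widehat G_D$, so $g^{-1}ug=\rho_D(g)^{-1}u\rho_D(g)$. Take $z=g\rho_D(g)^{-1}$.

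Otherwise $U$ contains a hyperbolic element $h$. By (T3), its axes $\alpha\subset T$ and $\alpha'\subset T'$ have the same closure. So $c'=h^\lambda c\in\alpha'$ for some vertex $c\in\alpha$ and some $\lambda\in\widehat{\mathbb Z}$. If $\lambda\in\mathbb Z$, take $z=1$.

Assume $\lambda\notin\mathbb Z$. The chain $\zeta=[c,c']$ has infinite support, contained in $\overline\alpha$. For $u\in U$, the chain $u\zeta+\zeta=[c,uc]+[c',uc']$ is finite. So the accumulation points of the support of $\zeta$ form a non-empty closed $U$-invariant subset of $\overline\alpha$. This set contains the $\langle h\rangle$-orbit of an edge of $\alpha$, and it follows that $U$ preserves $\alpha$.

If $u\in U$ reversed $\alpha$, then $uc'=h^{-\lambda}uc$ would be at finite distance from $h^\lambda c$. This gives $2\lambda\in\mathbb Z$, hence $\lambda\in\mathbb Z$. So $U$ acts on $\alpha$ by translations.

The pointwise stabilizer $P$ of $\alpha$ is parabolic, and $U\leq P\times P^\perp$. The projection of $U$ to $P^\perp$ acts faithfully on $\alpha$ by translations, so it is abelian. If $h_2$ is the projection of $h$, then $z=h_2^\lambda$ centralizes $U$ and $zc=c'$. ∎

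**Corollary 2.4.** *Let $G$ be a free product of finite groups. Two morphisms from a finitely generated group to $G$ that are conjugate in $\widehat G$ are conjugate in $G$.*

*Proof.* Let $g$ be the conjugator, $U$ the image of the first morphism, and $T$ a visual tree with finite stabilizers. Apply Lemma 2.3 to $G'=g^{-1}Gg$ and $T'=g^{-1}T$. Then $gz$ maps a vertex of $T$ into $T$, so $gz\in G$. ∎

## 3. Free products of finite groups

In this section $G=G_1*\dots*G_k$ and $G'=G_1'*\dots*G_k'$ are free products of non-trivial finite groups with the same profinite completion $\Pi$, and $G_i'$ is conjugate to $G_i$ in $\Pi$. By (T2), each non-trivial finite subgroup of $\Pi$ lies in a unique maximal finite subgroup. The latter is self-normalizing, and it is contained in $G$ as soon as it meets $G$ non-trivially.

A finitely generated subgroup of $G$ is *shared* if it lies in a conjugate of $G'$. An element is shared if it generates a shared subgroup.

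**Proposition 3.1.** *One of the following holds.*

- **(a)** *$G'$ is conjugate to $G$.*
- **(b)** *For some choice of the free decompositions and some $J$ with $2\leq|J|<k$, the subgroups $*_{i\in J}G_i$ and $*_{i\in J}G_i'$ have conjugate closures.*
- **(c)** *Every infinite shared subgroup is cyclic, and some isomorphism $G\to G'$ agrees with a conjugation on each shared subgroup.*

### 3.1. A local-global principle for modules

Let $F$ be a finitely generated free group, $R=\mathbb F_2[F]$ and $\widehat R=\mathbb F_2[[\widehat F]]$. The ring $R$ is coherent. We use the following from [GJ23]: $\widehat R$ is flat over $R$, and a finitely presented $R$-module $M$ embeds in its profinite completion $\widehat M=\widehat R\otimes_RM$. We also use that a product of two finitely generated subgroups of $F$ is closed in the profinite topology [RZ93].

**Lemma 3.2.** *Let $M$ be finitely presented, and let $d_1,\dots,d_m\in M$ be non-zero, with stabilizers $S_i\leq F$. Then each $S_i$ is finitely generated. If $g_i\in\widehat F$ and $\sum g_id_i=0$, then $g_i^{-1}g_j\in\overline{S_i}\,F\,\overline{S_j}$ for some $i\neq j$.*

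*Proof.* Fix a basis of $F$. Let $E\subset M$ be spanned by a finite set of elements $we$, where $e$ is a generator of $M$ and $w$ ranges over a suffix-closed set of words. Take this set large enough that $E$ contains the $d_i$ and all terms of the relators. Then $M$ is presented by $E$ and the relations $ae=e'$ that hold in $M$, with $a$ a basis letter and $e,e'\in E$.

Thus $M$ is the amalgam of the spaces $gE$ along the edges of the Cayley tree. In particular, an element lying in the span of each of the two sides of an edge lies in the spaces at both its endpoints.

It follows that, for $d\neq0$, the set $\tau(d)=\{g:d\in gE\}$ is a subtree. As $E$ is finite, the stabilizer of $d$ has finitely many orbits on $\tau(d)$. Hence $S_i$ is finitely generated.

Non-zero elements whose subtrees are non-empty and pairwise disjoint are linearly independent. Indeed, in a relation among them, some subtree $\tau(d)$ is separated from all the others by an edge leaving it. Then $d$ lies in the span of both sides of this edge, so $\tau(d)$ contains both endpoints, a contradiction.

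Suppose that the conclusion of the lemma fails. Then the compact sets $g_i\overline{\tau(d_i)}$ are pairwise disjoint. The elements $h\in F\setminus S_i$ such that $h\tau(d_i)$ meets $\tau(d_i)$ form finitely many double cosets of $S_i$, which are closed. So there is a finite index normal subgroup $H$ that avoids all these double cosets, and such that the sets $g_i\overline{\tau(d_i)}$ remain disjoint in $F/H$.

Choose $f_i\in F\cap\overline Hg_i$. Distinct elements of the orbits $Hf_id_i$ have disjoint subtrees, so these orbits form a basis of an $\mathbb F_2[H]$-submodule $M_0$. By flatness, $\widehat{M_0}$ embeds in $\widehat M$. Consider the functional on $M_0$ equal to 1 on the first orbit and to 0 on the others. It extends to $\widehat{M_0}$, and takes the value 1 on $\sum g_id_i$. This is a contradiction. ∎

**Corollary 3.3.** *For $d_1,\dots,d_m\in M$, every solution of $\sum g_id_i=0$ in $\widehat F^{\,m}$ is a limit of solutions in $F^m$. In particular, the stabilizer in $\widehat F$ of an element of $M$ is the closure of its stabilizer in $F$.*

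*Proof.* Discard the zero terms and use induction on $m$. By Lemma 3.2, $g_j=g_is_ifs_j$ with $f\in F$, $s_i\in\overline{S_i}$ and $s_j\in\overline{S_j}$. The corresponding two terms combine into $g_is_i(d_i+fd_j)$. Approximate the shorter solution by induction, and approximate $s_i$ and $s_j$ in $S_i$ and $S_j$. ∎

### 3.2. Cuts

In this subsection and the next, $G$ is not virtually cyclic, except where stated. Fix an open normal subgroup $\Pi_0\leq\Pi$ such that $F=G\cap\Pi_0$ and $F'=G'\cap\Pi_0$ are free. Primes denote objects attached to $G'$.

A *cut* is a clopen subset of $\partial G$, taken up to complement. A non-zero cut has finite stabilizer. Under symmetric difference, cuts form the module $\mathcal C=H^1(G;\mathbb F_2[G])=H^1(F;R)$, which is finitely presented over $R$. Computing with a basis of $F$ gives
$$\widehat{\mathcal C}=H^1(\Pi_0;\widehat R)=H^1(\Pi;\mathbb F_2[[\Pi]]).$$
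So $\mathcal C$ and $\mathcal C'$ have the same completion, on which $\Pi$ acts.

Let $Q\leq G$ be infinite and finitely generated. Let $\mathcal C_Q$ consist of the cuts that separate the limit set of no conjugate of $Q$. It is the kernel of restriction from $H^1(F;R)$ to finitely many modules $H^1(F\cap gQg^{-1};R)$. These are finitely presented, with completions $H^1(\Pi_0\cap g\overline Qg^{-1};\widehat R)$. By flatness:

**(∗)** *The closure of $\mathcal C_Q$ in $\widehat{\mathcal C}$ depends only on the conjugacy class of $\overline Q$ in $\Pi$.*

Two cuts $A,B$ *cross* if their four *corners* $A\cap B$, $A\cap B^c$, $A^c\cap B$, $A^c\cap B^c$ are non-empty. In the next two lemmas, actions on trees may invert edges.

**Lemma 3.4.** *Let $\mathcal A$ be a non-empty $G$-invariant set of non-zero cuts that contains the corners of any two of its members that cross. Then $G$ has a non-trivial splitting over finite groups whose edges define distinct cuts, which lie in $\mathcal A$ and span the same subspace as $\mathcal A$.*

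*Proof.* This is the thin cut argument of [DD89, Krö10]. Let $G$ act properly and cocompactly on a tree $\Gamma$ without leaves. Assign equivariantly to each non-zero cut $A$ a finite subtree $h(A)$ such that no component of its complement has its ends separated by $A$.

Crossing cuts have intersecting subtrees. So the number of translates of $B$ crossing $A$ is at most a constant times $|h(A)|\,|h(B)|$. We can therefore choose positive $G$-invariant weights $\varepsilon_B$ on the non-zero cuts such that
$$\omega(A)=\sum_{B\text{ crosses }A}\varepsilon_B$$
is always finite. The edges of $\Gamma$ whose cuts cross $A$ form a connected set, and $A$ is determined in a bounded neighbourhood of it, or of a vertex if it is empty. Hence only finitely many orbits of cuts have $\omega$ below a given bound.

Let $A,B$ cross, and let $X,X'$ be opposite corners. A cut crossing both $X$ and $X'$ crosses both $A$ and $B$. A cut crossing one of them crosses $A$ or $B$. Finally, $A$ crosses $B$ but no corner. Therefore $\omega(X)+\omega(X')<\omega(A)+\omega(B)$.

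Let $\mathcal E$ consist of the members of $\mathcal A$ that are not in the span of members with smaller $\omega$. It spans the same subspace as $\mathcal A$. Suppose that $A,B\in\mathcal E$ cross, with $\omega(A)\geq\omega(B)$. Arrange the corners $X_{ij}$ in a square whose rows sum to $A$ and whose columns sum to $B$.

Each row contains a corner with $\omega\geq\omega(A)$, say $X_{11}$ in the first row. Then $\omega(X_{22})<\omega(B)$, so $\omega(X_{21})\geq\omega(A)$, so $\omega(X_{12})<\omega(B)$. The second column contradicts $B\in\mathcal E$.

Thus no two members of $\mathcal E$ cross. Any finite union of orbits in $\mathcal E$ is then the edge set of a minimal $G$-tree [DD89]. A free splitting of $F$ with distinct edge cuts has boundedly many edge orbits, so $\mathcal E$ itself has finitely many orbits. ∎

**Lemma 3.5.** *Let $T$ and $T'$ be the trees of splittings of $G$ and $G'$ over finite groups. Suppose that the spans of their edge cuts have the same closure. If $K'$ is an infinite vertex stabilizer of $T'$, then $\overline{K'}$ is conjugate to the closure of a vertex stabilizer of $T$.*

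*Proof.* Put $L=\overline{K'}\cap\Pi_0$. In the sequence (T1) for $\widehat T$, the module $\mathbb F_2[[E(\widehat T)]]$ is free over $\widehat R$, and the components of the extension class are edge cuts of $T$. These are $\widehat R$-linear combinations of edge cuts of $T'$, so they restrict trivially to $L$. Hence $L$ fixes some $\xi\in\mathbb F_2[[V(\widehat T)]]$ of augmentation 1.

Let $P\simeq\mathbb Z_2$ be a subgroup of $L$. In each finite quotient of $V(\widehat T)$, the support of $\xi$ has odd size, so $P$ has a fixed point there. By compactness, $P$ fixes a vertex $v$. An infinite pro-2 group has no non-zero fixed vector in a free $\widehat R$-module, so $\xi=v$.

Thus $L$ fixes $v$, and no other vertex. Hence $\overline{K'}$ fixes $v$. By the symmetric argument, the stabilizer of $v$ fixes a vertex of $\widehat{T'}$, which must be the unique vertex fixed by $L$. ∎

### 3.3. Lines

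A *line* is the pair of fixed points in $\partial G$ of an element $u$ of infinite order. Distinct lines are disjoint. The stabilizer $E(u)$ of the line is infinite cyclic or infinite dihedral.

Apply (T3) to a tree with finite stabilizers. If $g\in\Pi$ conjugates an open subgroup of $\overline{\langle u\rangle}$ onto one of $\overline{\langle v\rangle}$, it maps the closure of one axis onto that of the other. So $g$ is the product of an element of $\overline{\langle v\rangle}$ and an element of $G$ carrying one axis to the other. Hence $\overline{E(u)}$ is the commensurator of $\overline{\langle u\rangle}$, and lines in distinct $G$-orbits give distinct $\Pi$-orbits.

Let $u\in G\cap G'$ have infinite order, and let $\langle t\rangle$ and $\langle t'\rangle$ be the maximal cyclic subgroups of $E(u)$ and $E'(u)$. They have the same closure and both contain $u$, so $t'=t^{\pm1}$. In the dihedral case, $E(u)=\langle t,a\rangle$ and $E'(u)=\langle t,at^\lambda\rangle$, and $\lambda\in\widehat{\mathbb Z}$ has the form $2\nu$ or $2\nu+1$. We obtain the following, which also holds when $G$ is infinite dihedral:

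**(∗∗)** *$E'(u)$ is conjugate to $E(u)$ by an element of $\overline{\langle t\rangle}$.*

Let $Y$ be a non-empty finite union of orbits of lines of shared elements. It has a counterpart $Y'$, with the same completion $\widehat Y$. We call $(G,Y)$ a *surface pair* if $G$ acts properly and cocompactly on a simply connected surface whose boundary components correspond equivariantly to the lines in $Y$.

**Lemma 3.6.** *One of the following holds.*

- **(i)** *$G'$ is conjugate to $G$.*
- **(ii)** *$G$ and $G'$ have non-trivial splittings over finite groups, with infinite vertex groups $K$ and $K'$ whose closures are conjugate.*
- **(iii)** *$(G,Y)$ and $(G',Y')$ are surface pairs.*

*Moreover, (ii) holds if some non-zero cut separates no line of $Y$.*

*Proof.* For a cut $A$, let $\delta A\in\mathbb F_2[Y]$ be the finite set of lines that it separates, and call $|\delta A|$ its *weight*. The map $\delta$ is restriction to the stabilizers of lines in $F$. So $\delta$ and $\delta'$ have the same completion $\widehat\delta$, and their cokernels $M$ and $M'$ have the same completion $\widehat M$. Write $[\beta]\in\widehat M$ for the class of a finite set $\beta\subset\widehat Y$. Let $\mu$ and $\mu'$ be the least weights of non-zero cuts.

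*Step 1: weight zero.* By flatness, $\ker\delta$ and $\ker\delta'$ have the same closure. If they are non-zero, apply Lemma 3.4 to their non-zero elements. The stabilizers of the lines in $Y'$ are elliptic in the resulting tree, so Lemma 3.5 gives (ii).

In the same way, (∗) gives (ii) whenever an infinite finitely generated subgroup $Q\leq G'$ has $\mathcal C'_Q\neq0$ and its closure is conjugate to that of a finitely generated subgroup of $G$.

From now on $\mu,\mu'\geq1$, so $\widehat\delta$ is injective.

*Step 2: minimal cuts.* Let $x'$ be a cut of $G'$ of weight $\mu'$. The lines of $\delta'x'$ are $\Pi_0$-translates of lines of $Y$, and their classes sum to zero. By Corollary 3.3, $\delta'x'$ is a limit of sets $\delta x$, where $x$ is a cut of $G$ of weight $\mu'$. By symmetry $\mu=\mu'$, and the cuts of weight $\mu$, which we call *minimal*, span submodules with the same closure.

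The weights of two opposite corners of crossing cuts have sum at most the sum of the weights of the cuts. So corners of crossing minimal cuts are minimal. Lemma 3.4 gives trees $T$ and $T'$ whose edges are minimal cuts. If either has an infinite vertex stabilizer, Lemma 3.5 gives (ii). So assume that both actions are proper.

If $\mu=2$, consider at each vertex the graph whose vertices are the incident edges and whose edges are the lines passing through. This graph is 2-regular. It is connected because $\mu>0$, so it is a cycle. Replacing vertices by polygons and edges by rectangles gives (iii). Assume now $\mu\neq2$.

*Step 3: the coherent case.* Call a subset of $\widehat Y$ *coherent* if some $\Pi$-translate of it lies in $Y$. For an edge $f$ of $T'$, let $x_f$ be its cut. Suppose that $\delta'x_f$ is coherent for every $f$. As $M$ embeds in $\widehat M$, we have $x_f\in g_f\mathcal C$ for some $g_f\in\Pi$.

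Non-zero cuts have trivial stabilizers in $F$. By Lemma 3.2 applied to $\mathcal C$, the coset $g_fG$ is therefore uniquely determined by $f$.

The cuts of the edges at a vertex of $T'$ sum to zero, and no proper non-empty subsum vanishes. Group these cuts by their cosets and apply Lemma 3.2 again: there is only one coset. Hence $g_fG=gG$ is independent of $f$, and it is fixed by $G'$. So $G'\leq gGg^{-1}$. Finitely generated subgroups of virtually free groups are separable, and $G'$ is dense, so (i) holds.

*Step 4: a common stabilizer.* Suppose that $L=\delta'x_f$ is not coherent for some $f$. Partition $L$ into the least possible number of coherent blocks. Each block has fewer than $\mu$ lines, so it has non-zero class.

By Lemma 3.2, there are two blocks whose union becomes coherent after each is moved by an element of $\Pi_0$ that fixes its class. By minimality of the partition, some block $\beta$ is not preserved by the stabilizer of $d=[\beta]$ in $\Pi_0$.

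Let $Q$ be the stabilizer of $d$ in $G'$. It is finitely generated. By Corollary 3.3, its closure is the stabilizer of $d$ in $\Pi$. Since $\beta$ is coherent, this is also conjugate to the closure of a finitely generated subgroup of $G$.

Some $q\in Q\cap F'$ moves $\beta$, so $Q$ is infinite. The set $\beta+q\beta$ is non-empty and has class zero, so $|\beta|\geq\mu/2$.

The set $\gamma=L\setminus\beta$ also has class $d$. If $Q\cap F'$ preserved $\gamma$, then $\gamma$ would be a single line. The blocks would be $\beta$ and $\gamma$, and moving them by elements fixing $d$ would only translate $L$. So $L$ would be coherent, which is false. Hence $|\gamma|\geq\mu/2$ too, and $|\beta|=\mu/2\geq2$.

By Step 1, it remains to prove that $\mathcal C'_Q\neq0$.

*Step 5: a cut avoiding $Q$.* No $q\in Q$ of infinite order fixes a line of $\beta$. Otherwise $\beta+q\beta$ would have fewer than $\mu$ lines, hence none, and $q$ would preserve a finite set of at least two lines. So $Q$ has infinite index, and its minimal subtree $T_Q$ is a proper subtree of $T'$.

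Let $A$ be a side of an edge of $T_Q$. This edge lies on the axis of some $q\in Q$ with attracting point in $A$. For large $n$, the lines of $q^n\beta$ lie inside $A$ and those of $q^{-n}\beta$ lie outside. Choose $Z$ with $\delta'Z=q^n\beta\cup q^{-n}\beta$, and put $A_1=A\cap Z$. Then
$$\delta'A_1=q^n\beta\cup\gamma_1,\qquad\delta'(A\setminus A_1)=q^n\beta\cup(\delta'A\setminus\gamma_1)$$
for some $\gamma_1\subset\delta'A$. Both cuts have weight at least $\mu$. So $|\gamma_1|=\mu/2$, and $A_1$ is minimal. Both $\gamma_1$ and $\delta'A\setminus\gamma_1$ have class $d$.

Suppose that the same edge lies in $gT_Q$, with $g\in G'\setminus Q$. We obtain in the same way a minimal cut $A_2\subset A$ such that $\gamma_2=\delta'A\cap\delta'A_2$ has size $\mu/2$ and class $gd\neq d$. So $\gamma_2$ is neither $\gamma_1$ nor its complement in $\delta'A$. Thus $\gamma_1\cap\gamma_2$, $A_1\setminus A_2$ and $A_2\setminus A_1$ are non-empty. Counting lines gives
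$$2\mu=|\delta'A_1|+|\delta'A_2|\geq|\delta'(A_1\setminus A_2)|+|\delta'(A_2\setminus A_1)|+2|\gamma_1\cap\gamma_2|>2\mu,$$
a contradiction.

Hence distinct translates of $T_Q$ have no common edge. Choose a vertex $y\in T_Q$ incident to an edge outside $T_Q$. The ends seen from $y$ through edges of $T_Q$ form a non-zero cut, which separates the ends of no translate of $T_Q$. It lies in $\mathcal C'_Q$. ∎

### 3.4. Proof of Proposition 3.1

We use induction on $\sum|G_i|$. The case $k\leq1$ is trivial. If no element of infinite order is shared, then shared subgroups are finite, and (c) holds for any isomorphism that is a conjugation on each $G_i$. So assume that an element of infinite order is shared. If $G$ is infinite dihedral, (∗∗) gives (a). Assume therefore that $G$ is not virtually cyclic and that (a) fails.

**First case: condition (ii) of Lemma 3.6 holds.** After conjugating $G'$, we have $\overline K=\overline{K'}$.

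Refine the splitting of $G$ by blowing up each vertex group into its minimal subtree in a Bass–Serre tree of the free product. Then collapse all edges with non-trivial stabilizer. The resulting tree has trivial edge stabilizers and finite vertex stabilizers. Its quotient is a tree, because $G$ is generated by torsion. The minimal subtree of $K$ survives, and its quotient by $K$ injects on edges, hence embeds, in this quotient tree.

So, for a suitable free decomposition of $G$, we have $K=*_{i\in J}E_i$ with $1\neq E_i\leq G_i$ and $|J|\geq2$. The closure of $*_{i\in J}G_i$ is generated by the maximal finite subgroups of $\Pi$ that meet $\overline K$ non-trivially. It is therefore also the closure of the corresponding free factor of $G'$. If $|J|<k$, we get (b).

Suppose $|J|=k$. Since $K\neq G$, the induction hypothesis applies to $K$ and $K'$. Passing to maximal finite subgroups shows that (a) or (b) for this pair implies the same for $G$ and $G'$. So assume (c) for $K$ and $K'$, with an isomorphism $\theta$.

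The group $G$ is a star of groups with centre $K$, edge groups $E_i$ and leaves $G_i$. The same holds for $G'$, and the two trees have the same completion. On $E_i$ we have $\theta=\mathrm{ad}(k_i)$ with $k_i\in\overline K$. Extending $\theta$ by $\mathrm{ad}(k_i)$ on $G_i$ gives an isomorphism $G\to G'$.

Suppose that a shared element is hyperbolic in this tree. By (T3), two edges of its axis that meet at a central vertex have a common translate in the tree of $G'$. Their stabilizers generate, up to conjugacy, an infinite non-cyclic subgroup shared by $K$ and $K'$. This contradicts (c).

So an infinite shared subgroup fixes a central vertex in both trees, and it fixes only one vertex of their completion. It is therefore conjugate to a subgroup shared by $K$ and $K'$. Thus (c) holds for $G$ and $G'$.

**Second case: condition (ii) fails.** Then every choice of $Y$ gives surface pairs. The action on the surface is faithful, since $G$ has no non-trivial finite normal subgroup. The quotient orbifold has a disc as underlying surface, because $G$ is generated by torsion [Arm68]. Take for $Y$ the orbit of the line of a shared element $u$, so that the orbifold has connected boundary.

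Suppose that the orbifold has mirrors. The boundary of the disc then consists of one boundary arc and a chain of mirrors. We have
$$G=N*\langle x_1\rangle*\dots*\langle x_r\rangle,$$
where $N$ is generated by the reflections in the mirrors and the $x_i$ correspond to the cone points. Up to conjugacy, $E(u)=\langle a,wbw^{-1}\rangle$ with $a,b\in N$ and $w=x_1\cdots x_r$. Consecutive mirrors generate finite groups, so $N$ lies in a single maximal finite subgroup and is equal to it.

By (∗∗) we may assume $E(u)\leq G'$. Then $G'$ contains $N$ and $wNw^{-1}$. These are conjugate in $G'$ and self-normalizing in $\Pi$, so $w\in G'$. If $r=1$, then $G\leq G'$, which gives (a). If $r\geq2$, then $w$ is a shared element of infinite order in a proper free factor, and the last assertion of Lemma 3.6 gives (ii). Both conclusions are excluded.

So there are no mirrors. Thus $G=\langle x_1\rangle*\dots*\langle x_k\rangle$, and $E(u)$ is conjugate to $\langle w\rangle$ with $w=x_1\cdots x_k$. This holds for each shared $u$. Two different orbits of lines would together give an orbifold with two boundary circles, which is impossible. So every shared element of infinite order is conjugate into $\langle w\rangle$.

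A product of high powers of two boundary elements with distinct lines is not a boundary element. Hence every infinite shared subgroup is conjugate into $\langle w\rangle$.

Similarly $G'=\langle x_1'\rangle*\dots*\langle x_k'\rangle$, with boundary element $x_1'\cdots x_k'$. By (∗∗), after conjugating $G'$ and choosing the orientation, this product equals $w$. Hurwitz moves reorder the factors without changing the product, so we may assume that $\langle x_i'\rangle$ is conjugate to $\langle x_i\rangle$. Comparing the two expressions for $w$ in the abelianization shows that $x_i'$ is conjugate to $x_i$. The isomorphism $x_i\mapsto x_i'$ proves (c). ∎

## 4. Free products of residually finite groups

### 4.1. Groupoids and bases

Let $G$ be the free product of finitely many finitely generated residually finite groups $(G_i)_{i\in I}$, of which $k$ are non-trivial. The indices of trivial groups serve as base points.

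Let $\mathcal G=I\times G\times I$ be the groupoid with object set $I$ and product $(i,g,j)(j,h,l)=(i,gh,l)$. We view $G_i$ as a group of loops at $i$. Define $\widehat{\mathcal G}$ and $\mathcal G^\sharp$ in the same way from $\widehat G$ and from the abstract free product $G^\sharp$ of the $\widehat G_i$. Recall that $G^\sharp$ embeds in $\widehat G$.

All functors fix the objects. So they have the form
$$(i,g,j)\mapsto(i,\,c_i^{-1}\varphi(g)c_j,\,j)$$
for a group morphism $\varphi$ and elements $c_i$.

A *basis* is a subset of $\mathcal G$ that forms a spanning tree on $I$ and, together with the $G_i$, generates $\mathcal G$ freely. Up to multiplication by the $G_i$, bases correspond to $G$-trees with vertex set $V=\bigsqcup_iG/G_i$ and trivial edge stabilizers whose quotient is a tree. The *length* of $(i,g,j)$ is the number of basis letters in its normal form. It is the distance from $G_i$ to $gG_j$ in the corresponding tree.

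**Theorem 4.1.** *Let $\Phi$ be an automorphism of $\widehat{\mathcal G}$ that maps each $\widehat G_i$ onto itself. Let $\Sigma\subset\mathcal G$ be finite. Suppose that for each $w\in\Sigma$, from $i$ to $j$, there is $w'\in\mathcal G$ with $\Phi(w)\in\widehat G_i\,w'\,\widehat G_j$.*

*Then there is an automorphism $\Phi_1$ that agrees with $\Phi$ on $\Sigma$ and on each $\widehat G_i$, and there are bases $\mathcal B,\mathcal B'$ with a bijection $e\mapsto e'$, such that $\Phi_1(e)\in\widehat G_i\,e'\,\widehat G_j$ for each $e\in\mathcal B$ from $i$ to $j$.*

Put $\Sigma'=\{w':w\in\Sigma\}$. The hypothesis and the conclusion are unchanged if we replace $(\Phi,\Sigma)$ by $(\Phi^{-1},\Sigma')$. A *model* for $(\Phi,\Sigma)$ is a functor $\mathcal G\to\mathcal G^\sharp$ that agrees with $\Phi$ on $\Sigma$ and on each $G_i$.

**Lemma 4.2.** *If $(\Phi,\Sigma)$ and $(\Phi^{-1},\Sigma')$ have models, then the conclusion of Theorem 4.1 holds.*

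*Proof.* Let $\ell$ and $\ell'$ be the least total lengths of $\Sigma$ and $\Sigma'$ over all bases. By symmetry, assume $\ell'\leq\ell$. Choose $\mathcal B'$ realizing $\ell'$, and let $T^\sharp$ be the corresponding tree of $G^\sharp$.

A model $\psi$ for $(\Phi,\Sigma)$ gives an action of $G$ on $T^\sharp$ and an equivariant map $V\to T^\sharp$. Let $T_1$ be the convex hull of the image.

The image $H$ of $G$ in $G^\sharp$ is generated by elliptic subgroups. So $T_1/H$ is a finite tree, and $H$ is the free product of the vertex groups. Killing the generators shows that vertices outside the image of $V$ have trivial stabilizers. The retraction $G^\sharp\to\widehat G_i$ shows that the vertex corresponding to $G_i$ has the image of $G_i$ as its full stabilizer. Hence $H\simeq G$. Since $G$ is Hopfian, the map $G\to H$ is an isomorphism, and $V$ embeds in $T_1$.

Collapse a forest of $T_1/G$ that joins each extra vertex to exactly one vertex of $V/G$. This gives a basis $\mathcal B$. The paths in $T_1$ representing $\Sigma$ have total length $\ell'$. If one of them passed through an extra vertex, we could include one of its edges in the forest, and we would get $\ell<\ell'$. So these paths only visit $V$.

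It follows that $\psi(e)\in\widehat G_i\,e'\,\widehat G_j$ for each $e\in\mathcal B$ occurring in $\Sigma$, where $e'$ is the element of $\mathcal B'^{\pm1}$ with the same endpoints.

For the other $e\in\mathcal B$, let $e'$ be the product along the path in the spanning tree $\mathcal B'$ that has the same endpoints as $e$. Then $\{e':e\in\mathcal B\}$ is again a basis. Define $\Phi_1$ to be $\Phi$ on each $\widehat G_i$, to be $\psi$ on the basis elements occurring in $\Sigma$, and to send each other $e$ to $e'$. ∎

**Lemma 4.3.** *If models always exist for free products of at most $k$ non-trivial finite groups, then they exist whenever at most $k$ factors are non-trivial.*

*Proof.* A model is determined by its values on a basis. So it amounts to a solution in $G^\sharp$ of a finite system of equations with coefficients in $\bigcup_i\widehat G_i$.

For each $i$, take a decreasing sequence of characteristic open subgroups $N_{i,n}\leq\widehat G_i$ with trivial intersection. The automorphism $\Phi$ descends to the completion of $G^{(n)}=*_i(\widehat G_i/N_{i,n})$. By hypothesis, the system has a solution in each $G^{(n)}$. We now argue as in [DL08].

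After adding unknowns, each equation either identifies an unknown with a coefficient or has the form $xyz=1$. For a solution of the latter in $G^{(n)}$, the reduced words are concatenations
$$x=paq^{-1},\qquad y=qbr^{-1},\qquad z=rcp^{-1},$$
where $a,b,c$ are possibly trivial letters from one factor and $abc=1$.

Call these letters, the coefficients and their inverses *special*. They are indexed by a set independent of $n$. After passing to a subsequence, each special letter stays in one factor and converges in the corresponding $\widehat G_i$, and the equalities among special letters and 1 do not depend on $n$.

Fix one $n$ in the subsequence. In its solution, replace each special letter by its limit and every other letter by 1. This substitution is well defined and commutes with inversion, so it gives a solution in $G^\sharp$. ∎

### 4.2. Proof of Theorem 4.1

By Lemmas 4.2 and 4.3, it suffices to construct a model when the $G_i$ are finite. We use induction on $k$, so we may use Theorem 4.1 for fewer non-trivial factors.

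Add the elements of the $G_i$ to $\Sigma$. Note that $\Phi(\Sigma)\subset\mathcal G$. Let $\varphi$ be the automorphism of $\widehat G$ underlying $\Phi$, and apply Proposition 3.1 to $G$ and $G'=\varphi^{-1}(G)$.

*Cases (a) and (c).* Composing the given isomorphism $G\to G'$ with $\varphi$ yields $\theta\in\mathrm{Aut}(G)$. On each shared subgroup, $\theta$ is conjugate in $\widehat G$ to $\varphi$.

Consider a connected component of the subgroupoid generated by $\Sigma$, and its group of loops $U$ at some object. This group is shared, and $\Phi$ maps it into $G$. By Corollary 2.4, $\theta|_U$ and $\Phi|_U$ are conjugate in $G$.

Take the conjugator as the element $c_i$ at this object. Choose the other $c_j$ in the component so that the functor defined by $\theta$ and the $c_j$ agrees with $\Phi$ on a spanning tree. Doing this in each component gives a model.

*Case (b).* Compose $\Phi$ on both sides with automorphisms of $\mathcal G$ that fix each $G_i$. We may then assume that $\varphi$ maps the closure of $G_0=*_{i\in J}G_i$ to a conjugate of itself.

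Add an object $0$ carrying $G_0$, and let the objects in $J$ carry the trivial group. The groups $G_i$, for $i\in J$, are still recorded by $\Sigma$. There are now fewer than $k$ non-trivial factors, so Theorem 4.1 provides $\Phi_1$, $\mathcal B$ and $\mathcal B'$. For each oriented basis element, write $\Phi_1(e)=a_ee'b_e$. The only letters here that may lie outside $G$ are those at the object $0$.

In the normal form of $w\in\Sigma$, each syllable at $0$ appears as $e^{-1}gf$, with $g\in G_0$ and with $e,f$ starting at $0$. The corresponding syllable of $\Phi_1(w)\in\mathcal G$ is $a_e^{-1}\Phi_1(g)a_f$. By uniqueness of normal forms, it lies in $G_0$.

These syllables form a finite set as in Theorem 4.1 for the free product $G_0$, with one additional base point for each $e$ starting at $0$, and with $c_e=a_e$. Since $|J|<k$, there is a model. It consists of an endomorphism $\theta_0$ of $G_0$ and elements $a_e^*\in G_0$ satisfying
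$$(a_e^*)^{-1}\theta_0(g)a_f^*=a_e^{-1}\Phi_1(g)a_f$$
for all these syllables. In the definition of $\Phi_1$, replace its restriction to $G_0$ by $\theta_0$, and each such $a_e$ by $a_e^*$. The result is a model for $(\Phi,\Sigma)$. ∎

## 5. Profinite homogeneity in graph products

We return to a graph product $G$ of finite groups with vertex set $S$.

### 5.1. Diagrams

A *diagram* over $G$ consists of finitely many transitive $G$-sets with parabolic stabilizers, its *sorts*, and finitely many equivariant maps between them, its *arrows*. The completion of a sort $G/P$ is $\widehat G/\overline P$.

A *problem* over $G$ consists of two diagrams $(X_j)$ and $(X_j')$ with the same indexing, and a *profinite isomorphism* between them. This is a pure automorphism $\Phi$ of $\widehat G$, together with $\Phi$-equivariant homeomorphisms $\widehat X_j\to\widehat{X_j'}$ that commute with the arrows. We also denote these maps by $\Phi$. Composing $\Phi$ with the action of an element of $\widehat G$ is regarded as giving the same problem. The stabilizers in $X_j$ and $X_j'$ have the same type $D_j$, and $D_j$ is invariant.

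A *solution* is a pure automorphism $\theta$ of $G$, together with $\theta$-equivariant bijections $X_j\to X_j'$ that commute with the arrows. It is not required to approximate $\Phi$.

**Theorem 5.1.** *Every problem has a solution.*

We prove a relative version. Let $B\subset S$, and let $\mathcal Q$ be a problem over $G_B$ with a one-point sort $\{o\}$ that receives an arrow from every other sort. We call $\mathcal Q$ a *face* of a problem $\mathcal P$ over $G$ if two conditions hold:

- the diagrams of $\mathcal P$ contain the diagrams induced from those of $\mathcal Q$ by $G\times_{G_B}(\cdot)$;
- the profinite isomorphism of $\mathcal P$, normalized so as to fix $o$, restricts to that of $\mathcal Q$.

Any solution of $\mathcal P$, normalized by an element of $G$ so as to fix $o$, then restricts to a solution of $\mathcal Q$.

**Proposition 5.2.** *Let $\mathcal Q$ be a face of $\mathcal P$. By adding sorts and arrows, one can enlarge $\mathcal Q$ to a problem $\mathcal Q^+$ over $G_B$ such that the restriction to $\mathcal Q$ of any solution of $\mathcal Q^+$ extends to a solution of $\mathcal P$.*

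Theorem 5.1 is the case $B=\varnothing$: add the sort $G$ to $\mathcal P$, and note that a problem over the trivial group has a solution.

### 5.2. An invariant splitting

**Lemma 5.3.** *Let $\mathcal Q$ be a face of $\mathcal P$, with $B\neq S$. Suppose that $|S|\geq2$ and that $S$ is not a non-trivial join. We can change $\Phi$, and twist the two diagrams by pure automorphisms of $G$, without changing the face, so that there is a visual splitting*
$$G=G_{A_1}*_{G_E}G_{A_2},\qquad A_1,A_2\neq S,$$
*with $\Phi(\widehat G_{A_i})=\widehat G_{A_i}$ for $i=1,2$, and with $B\subset A_1$ or $B\subset A_2$.*

*Proof.* Let $\mathcal D$ be the set of types $D_j$; it contains $B$. For non-empty $Z\subset S$, call $D\in\mathcal D$ a *connector* for $Z$ if $Z\not\subset D$. Let $\Gamma_Z$ be the graph on $S\setminus Z^\perp$ in which two vertices are joined if they are adjacent or lie in a common connector.

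Call $Z$ *separating* if $Z\not\subset B$ and $\Gamma_Z$ is disconnected. For $s\notin B$, the set $\{s\}$ is separating, because $s$ is isolated in $\Gamma_{\{s\}}$ and $\mathrm{st}(s)\neq S$. Choose $Z$ maximal separating, and put $C=Z^\perp$ and $N=Z\cup C$.

The set $C^\perp\cap\bigcap\{D\in\mathcal D:Z\subset D\}$ contains $Z$ and defines the same graph, so it equals $Z$. By Lemma 2.2, $Z$ and $N$ are invariant. Normalize $\Phi$ so that it preserves $\widehat G_Z$, and hence $\widehat G_N$.

For a component $K$ of $\Gamma_Z$, let $\partial K$ consist of the vertices of $C$ that are adjacent to $K$ or lie in a connector meeting $K$. Put $L_K=K\cup\partial K$.

*Claim 1: $L_K$ is invariant.* Let $s\notin L_K$. For $t\in K$ we have $t\notin\mathrm{st}(s)$, so $\Phi(G_t)$ fixes a unique vertex of $\widehat T_s$, whose stabilizer has type $S\setminus s$. If $t'$ is adjacent to $t$, then $\Phi(G_{t'})$ fixes the same vertex. If $t$ lies in a connector $D$, then $s\notin D$, so $\Phi(\widehat G_D)$ fixes some vertex, and it must be this one.

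Hence $\Phi(\widehat G_{L_K})$ is conjugate into $\widehat G_{S\setminus s}$ for each $s\notin L_K$. By Lemma 2.1(1), it is conjugate into $\widehat G_{L_K}$. The same holds for $\Phi^{-1}$.

*Claim 2: write $L=L_K$ and $\Phi(\widehat G_L)=g\widehat G_Lg^{-1}$. Then $g\in\widehat G_N\widehat G_L$.* We may change $g$ within this double coset, by renormalizing $\Phi$.

If there is $t\in K\cap Z$, then $\Phi(G_t)$ is conjugate to $G_t$ both by an element of $\widehat G_N$ and by an element of $g\widehat G_L$. The normalizer of $G_t$ lies in $\widehat G_L$, so the claim follows.

Suppose $K\cap Z=\varnothing$. Then $\partial K=N\cap L$ is invariant, and $\Phi(\widehat G_{\partial K})$ lies in both $\widehat G_N$ and $g\widehat G_Lg^{-1}$. By Lemma 2.1(2), we may assume $g\in\widehat G_{(\partial K)^\perp}$.

Let $D\in\mathcal D$ contain $Z$ and some $t\in K$. The conjugate $\Phi(\widehat G_D)$ of $\widehat G_D$ contains $\widehat G_Z$. By Lemma 2.1(2), the conjugator can be taken in $\widehat G_C$. Comparing conjugators for $G_t$ gives $g\in\widehat G_C\widehat G_D\widehat G_L$. This condition depends only on the double coset of $g$.

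If $g\in\widehat G_Y$ for some $Y\subset S$, applying $\rho_Y$ now lets us replace $g$ by an element of $\widehat G_{Y\cap D}$. Doing this for each such $D$ in turn, we may assume $g\in\widehat G_{Z'}$, where
$$Z'=(\partial K)^\perp\cap\bigcap\{D\in\mathcal D:Z\subset D,\ D\cap K\neq\varnothing\}.$$

We have $Z\subset Z'$ and $\partial K\subset Z'^\perp\subset C$. Every connector for $Z'$ that meets $K$ is a connector for $Z$. So $K$ is a union of components of $\Gamma_{Z'}$, and it misses $Z$. Thus $Z'$ is separating, and $Z'=Z$ by maximality. This proves Claim 2.

*First case: $Z\neq S$.* Since $S$ is not a join, $N\neq S$. Choose a component $K\not\subset Z$, and put
$$A_1=L_K,\qquad A_2=S\setminus(K\setminus Z)=N\cup\bigcup_{K'\neq K}L_{K'}.$$
These are proper subsets, and they define a visual splitting. By Claim 2, after normalizing by an element of $\widehat G_N$, the map $\Phi$ preserves both $\widehat G_{A_1}$ and $\widehat G_{A_2}$. Since $B$ is a connector, it lies in $A_1$ or in $A_2$.

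*Second case: $Z=S$.* Now $G$ is the free product of the groups $G_K$, over the components $K$ of $\Gamma_S$. By Claim 1, $\Phi(\widehat G_K)=c_K\widehat G_Kc_K^{-1}$ for some $c_K$. We ignore one-point sorts. For every other sort, $D_j$ lies in a single component.

Choose $o_j\in X_j$ and $o_j'\in X_j'$ with stabilizer $G_{D_j}$, and write $\Phi(o_j)=c_jo_j'$. Let $I$ consist of the components $K$, carrying $G_K$, and of the indices $j$ with $D_j=\varnothing$, carrying the trivial group. Let $i(j)$ be the component containing $D_j$, or $j$ itself if $D_j$ is empty. By Lemma 2.1(2), $c_{i(j)}^{-1}c_j$ lies in the completed group at $i(j)$.

The automorphism $\Phi$ and the $c_i$ define an automorphism of $\widehat{\mathcal G}$. An arrow $X_j\to X_l$ sends $o_j$ to $wo_l$, and its counterpart sends $o_j'$ to $w'o_l'$. Compatibility with $\Phi$ means that
$$c_j^{-1}\Phi(w)c_l\in w'\widehat G_{D_l}.$$
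So Theorem 4.1 applies to the set $\Sigma$ of all these elements $(i(j),w,i(l))$.

Replace $\Phi$ and the $c_i$ by those of $\Phi_1$, keeping the elements $c_{i(j)}^{-1}c_j$ fixed. The maps $c_j^{-1}\Phi(\cdot)c_j$ on $\widehat G_{D_j}$ and the elements $c_j^{-1}\Phi(w)c_l$ do not change. So we obtain a profinite isomorphism of the same diagrams, with the same face.

Choose an element of $\mathcal B$ that separates two components in the spanning tree. It and its counterpart in $\mathcal B'$ define two free splittings of $G$, and up to conjugation $\Phi_1$ carries the completion of the first to that of the second. Each is the image of the same visual splitting $G_{A_1}*G_{A_2}$ under an automorphism that is a conjugation on each $G_K$. Twisting the diagrams by these automorphisms keeps stabilizers parabolic and preserves the face. ∎

### 5.3. Positions in the tree

Fix a splitting as in Lemma 5.3, with tree $T$ and base edge $\varepsilon_0$. We use $\Phi$ to identify the two sides. Thus one profinite group $\Pi$ contains $G$ and $G'$, one profinite tree contains $T$ and $T'$, and $\widehat X_j$ contains $X_j$ and $X_j'$.

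An equivariant construction performed on both sides is *common* if the two versions have the same completion. By conjugating $G'$, we can always arrange that a given point of $X_j$ also lies in $X_j'$.

A sort, or one of its points, is *thin* if its type is contained in $E$. Every arrow into a thin sort starts at a thin sort. For a point $x$ that is not thin, let $\tau(x)$ be the minimal subtree of its stabilizer $P=gG_Dg^{-1}$.

If $P$ is elliptic, $\tau(x)$ is the unique vertex of $\widehat T$ fixed by $P$. Otherwise it is the subtree with edge set $gG_D\varepsilon_0$. The vertices of its closure are then the fixed vertices of the $\overline P$-conjugates of the groups $gG_sg^{-1}$ with $s\in D\setminus E$. By (T2), this closure is the smallest $\overline P$-invariant profinite subtree. In both cases $\tau$ is common.

A *position* for a thin sort is a common equivariant map from that sort to the vertices of $T$.

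**Lemma 5.4.** *We can change the homeomorphisms $\widehat X_j\to\widehat{X_j'}$, without changing the face, so that every thin sort has a position.*

*Proof.* *Step 1: frames.* Let $G^+$ be the graph product obtained by adding a vertex $t$, with group $\mathbb Z/2$ and link $E$. Extend $\Phi$ by fixing $t$. For an edge $\varepsilon=g\varepsilon_0$ of $\widehat T$, put $t_\varepsilon=gtg^{-1}$.

A *frame* is a subgroup $R=gG^+_{D\cup\{t\}}g^{-1}$ with $g\in G$ and $D\subset S$. Let $F(R)$ be the subtree with edge set $gG_D\varepsilon_0$. It is a visual tree of $R\cap G=gG_Dg^{-1}$. Applying a retraction shows that $\varepsilon\in\overline{F(R)}$ if and only if $t_\varepsilon\in\overline R$. In particular, the edges of $T$ in $\overline{F(R)}$ are exactly those of $F(R)$. By Lemma 2.1(2), a parabolic subgroup of $G^+$ containing some $t_\varepsilon$, with $\varepsilon\in T$, is a frame.

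Suppose that $\overline{F(R_1)}$ and $\overline{F(R_2)}$ have a common edge. By Lemma 2.1(3), $R_1\cap R_2$ is dense in $\overline{R_1}\cap\overline{R_2}$, so it contains a conjugate $gtg^{-1}$ with $g\in G^+$. By Lemma 2.1(2), both frames still contain this conjugate after $g$ is replaced by its retraction to $G$. So $R_1\cap R_2$ is a frame.

We also need the following observation. Let $F_1,F_2$ be common subtrees, each a vertex or of the form $F(R)$, whose closures have no common edge. Then the shortest path $\gamma$ from $F_1$ to $F_2$, which may be a single vertex, is common. Indeed, let $\gamma'$ be the corresponding path in $T'$. By (T1),
$$\gamma+\gamma'=\zeta_1+\zeta_2,$$
where $\zeta_i$ is the chain in $\overline{F_i}$ joining the two endpoints there. The chains $\gamma+\gamma'$, $\zeta_1$ and $\zeta_2$ have pairwise disjoint supports, so all three vanish.

*Step 2: propagation.* For thin $x$, let $R_0(x)=\mathrm{Stab}(x)^\perp$, computed in $G^+$. This frame is common by Lemma 2.2(2), and $F(R_0(x))$ is the fixed subtree of $\mathrm{Stab}(x)$.

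Let $x\mapsto y$ be an arrow between thin sorts. A position for $y$ gives one for $x$. Conversely, a position for $x$ gives one for $y$, by projection to $F(R_0(y))$. This projection is independent of the choice of $x$ over $y$, and it is common by Step 1.

So it suffices to find one position in each connected component of the finite graph formed by the thin sorts and the arrows between them. Fix such a component. If it has an arrow to an elliptic sort that is not thin, then $\tau$ provides a position. Assume that it has none.

*Step 3: minimal frames.* For each sort of the component, choose a common equivariant family of frames $R(x)\leq R_0(x)$ whose type is minimal. For non-elliptic $y$, let $R(y)$ be generated by $\mathrm{Stab}(y)$ and the $t_\varepsilon$ with $\varepsilon\in\tau(y)$. This is a common frame, and $R(y)\cap G=\mathrm{Stab}(y)$.

Consider an arrow $x\mapsto y$ starting in the component. If $\overline{F(R(x))}$ and $\overline{F(R(y))}$ have no common edge, the initial vertex of the shortest path between them is a position for $x$, and we are done.

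Otherwise $R(x)\cap R(y)$ is a common family of frames, so $R(x)\leq R(y)$ by minimality. If $y$ is thin, $\mathrm{Stab}(y)$ therefore centralizes $R(x)$. So $R(x)$ depends only on $y$, and minimality gives $R(x)=R(y)$.

We are left with the following situation. Choose a point $x_0$ lying on both sides. Let $\Omega$ be the set of points reached from $x_0$ by following arrows between thin sorts in either direction. Then $R$ is constant on $\Omega$. The group $P=R\cap G$ fixes every non-thin point that is the image of a point of $\Omega$ under an arrow. The stabilizers of points of $\Omega$ lie in $P^\perp$.

*Step 4: twisting.* The stabilizer $H\leq G$ of $\Omega$ normalizes $P$, so $H\leq P\times P^\perp$. Let $U$ be its projection to $P$. Since $H$ is generated by finitely many elements and finitely many point stabilizers, $U$ is finitely generated. Define $H'$, $P'$ and $U'$ on the other side.

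We have $U=U'$. To see this, take a path in $\Omega$ from $x_0$ to $hx_0$, with $h\in H$. Follow the same sequence of arrows on the other side, from $x_0$ to some $h'x_0$ with $h'\in H'$. At each step the only freedom is the stabilizer of the current point. By induction, the two paths differ at each step by an element of $\overline{P^\perp}$. So $h$ and $h'$ have the same projection to $\overline P$.

Apply Lemma 2.3 to $P$ and $P'$, acting on $F(R)$ and $F(R')$. We get a vertex $c\in F(R)$ and an element $z\in\overline P$ centralizing $U$, with $zc\in F(R')$. Then $z$ centralizes $\overline H$. So
$$\sigma(gx)=gz^{-1}x\qquad(g\in\Pi,\ x\in\Omega)$$
is a well-defined $\Pi$-equivariant automorphism of the completed sorts of the component. Extend it by the identity on all other sorts. It commutes with the arrows inside the component. It also commutes with the arrows leaving it, because $z\in\overline P$.

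Compose the identification of the two sides with $\sigma$. The pair $(x_0,c)$ now corresponds to $(z^{-1}x_0,c)$, which is a translate of the pair $(x_0,zc)$ on the side of $G'$. So $x_0\mapsto c$ defines a position.

*Step 5: the face.* Let $b$ be the sort induced from $\{o\}$. It is elliptic, by Lemma 5.3. If $b$ is not thin, every thin sort of the face has an arrow to $b$, so its component is treated in Step 2 without twisting.

If $b$ is thin, the whole face lies in one component, and we take $x_0=o$. Then $\sigma$ acts on the fibre over $o$ by the single element $z^{-1}$, which centralizes the stabilizer of $o$. In both cases the face is unchanged. ∎

### 5.4. Proofs of the main results

*Proof of Proposition 5.2.* We use induction on $|S|$. If $B=S$, take $\mathcal Q^+=\mathcal P$. If $|S|=1$ and $B=\varnothing$, then $\Phi$ is itself a solution, and it extends the unique solution of $\mathcal Q$.

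Suppose that $S$ is a non-trivial join, so that $G$ is a direct product of two special subgroups. Pure automorphisms, sorts and arrows all decompose as products. So $\mathcal P$ and $\mathcal Q$ are products of problems $\mathcal P_i$ with faces $\mathcal Q_i$, for $i=1,2$. By induction we get $\mathcal Q_1^+$ and $\mathcal Q_2^+$. Regard these as problems over $G_B$, and add them to $\mathcal Q$, together with the projections from each sort of $\mathcal Q$ to its two factors. The result is the required $\mathcal Q^+$.

Otherwise apply Lemmas 5.3 and 5.4. For thin $x$, let $\tau(x)$ be its position. If a point $x$ of the face lies over $y\in b$, we use $\tau(y)$ as the position of $x$. Thus $\tau(x)=\tau(y)$ for all such $x$, thin or not.

We now build a diagram lying over $T$. It contains the three orbits of vertices and edges of $T$, and the following sorts and arrows.

- For each $j$, take the orbits of pairs $(x,c)$, where $x\in X_j$ and $c$ is a vertex or an edge of $\tau(x)$. Include the endpoint maps and the projections to $T$. These pairs form a graph whose set of connected components is $X_j$.
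- For an arrow $a$ with $\tau(x)\subset\tau(ax)$, include the maps $(x,c)\mapsto(ax,c)$. This covers all arrows starting at sorts that are not thin, and all arrows of the face.
- For any other arrow $a$, the stabilizer of $x$ fixes the shortest path from $\tau(x)$ to $\tau(ax)$. Take the orbits of pairs $(x,c)$ with $c$ on this path, with their endpoint maps and projections to $T$. Include the maps from the initial and terminal pairs to $(x,\tau(x))$ and to the corresponding pair $(ax,c)$.

There are finitely many sorts, and their stabilizers are parabolic. The construction is common, by Lemma 5.4 and the observation on shortest paths in its proof. So it defines a problem $\widetilde{\mathcal P}$. A solution of $\widetilde{\mathcal P}$ induces a solution of $\mathcal P$: pass to connected components, and follow the paths to recover the arrows.

For $i=1,2$, let $\mathcal P_i$ be the problem over $G_{A_i}$ formed by everything lying over the $i$-th endpoint of $\varepsilon_0$ or over its incident edges. Let $\mathcal P_E$ be the problem over $G_E$ formed by everything lying over $\varepsilon_0$. It is a face of both $\mathcal P_1$ and $\mathcal P_2$. Solutions of $\mathcal P_1$ and $\mathcal P_2$ that agree on $\mathcal P_E$ glue to a solution of $\widetilde{\mathcal P}$.

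The sorts induced from $\mathcal Q$ reappear in $\widetilde{\mathcal P}$ as pairs $(x,\tau(x))$, all lying over one orbit of vertices, say the second. By Lemma 2.1(2), an element centralizing $G_B$ carries $\tau(o)$ to the second endpoint of $\varepsilon_0$. Translating by such an element on each side exhibits $\mathcal Q$ as a face of $\mathcal P_2$.

Apply the induction hypothesis to $\mathcal P_1$ and its face $\mathcal P_E$, to get $\mathcal P_E^+$. Add the induced sorts and arrows to $\mathcal P_2$, obtaining a problem $\mathcal P_2^+$ that has both $\mathcal P_E^+$ and $\mathcal Q$ as faces. Apply the induction hypothesis to $\mathcal P_2^+$ and $\mathcal Q$, to get $\mathcal Q^+$.

Take a solution of $\mathcal Q^+$. Its restriction to $\mathcal Q$ extends to a solution of $\mathcal P_2^+$. After normalization, the latter restricts to a solution of $\mathcal P_E^+$, whose restriction to $\mathcal P_E$ extends to $\mathcal P_1$. Gluing, and then undoing the normalization, gives the required solution of $\mathcal P$. ∎

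*Proof of Theorems 1.2 and 1.1.* By Lemma 2.2(1), we may assume that the given automorphism $\Phi$ is pure. Write $\Phi(u_j)=c_jv_jc_j^{-1}$.

For each $j$, take a sort $X_j=G$. For each entry $u$ of $u_j$, take another copy of $G$, with the two arrows $g\mapsto g$ and $g\mapsto gu$ to $X_j$. Define a second diagram from the $v_j$ in the same way. The maps $g\mapsto\Phi(g)c_j$ form a profinite isomorphism between these diagrams.

By Theorem 5.1 there is a solution. It is given on $X_j$ by $g\mapsto\theta(g)d_j$ for some $d_j\in G$. Compatibility with the arrows gives $\theta(u_j)=d_jv_jd_j^{-1}$. This proves Theorem 1.2, and the case $m=1$ gives Theorem 1.1. ∎

*Proof of Corollary 1.3.* The group $\mathrm{Aut}(\widehat G)$ is compact, so its orbits in $\widehat G^{\,n}$ are closed. By Theorem 1.1, their intersections with $G^n$ are the $\mathrm{Aut}(G)$-orbits. This proves the first assertion.

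The remaining argument is standard; compare [HMP20, GJ23]. Clearly (1) implies (2), and (2) implies (3) by Möbius inversion over the subgroups of $Q$. Assume (3), and let $N_r$ be the intersection of the normal subgroups of $G$ of index at most $r$. Every epimorphism $G\to G/N_r$ has kernel $N_r$. So some automorphism of $G/N_r$ maps the image of $u$ to that of $v$. By compactness, some automorphism of $\widehat G$ maps $u$ to $v$, and Theorem 1.1 gives (1). ∎
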